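\documentclass[11pt,a4paper]{article}
\usepackage{amssymb,amsmath,amsthm}

\newcommand{\KG}{\operatorname{KG}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\Ext}{\operatorname{Ext}}
\newcommand{\rad}{\operatorname{rad}}
\newcommand{\soc}{\operatorname{soc}}
\newcommand{\add}{\operatorname{add}}
\newcommand{\tor}{\operatorname{tor}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\coker}{\operatorname{coker}}
\newcommand{\Spec}{\operatorname{Spec}}
\newcommand{\Amod}{A\mbox{-}{\rm mod}}
\newcommand{\cC}{\mathcal C}\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}\newcommand{\cH}{\mathcal H}
\newcommand{\cI}{\mathcal I}\newcommand{\cJ}{\mathcal J}
\newcommand{\cM}{\mathcal M}\newcommand{\cN}{\mathcal N}
\newcommand{\cO}{\mathcal O}\newcommand{\cP}{\mathcal P}
\newcommand{\cT}{\mathcal T}\newcommand{\cY}{\mathcal Y}
\newcommand{\lam}{\lambda}\newcommand{\eps}{\varepsilon}
\newcommand{\om}{\omega}

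\newtheorem{theorem}{Theorem}[section]
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{example}[theorem]{Example}

\begin{document}

\title{Algebras with Krull--Gabriel dimension are domestic}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that every finite-dimensional algebra over an algebraically closed field whose Krull--Gabriel dimension is defined is domestic. This establishes, for all algebras, one of the two implications in a conjecture of Prest. We also show that such an algebra has only finitely many tubes outside its one-parameter families.
\end{abstract}

\tableofcontents

\section{Introduction}

The Krull--Gabriel dimension, $\KG(A)$, of a finite-dimensional algebra $A$ counts the steps needed to exhaust the category of finitely presented functors on $A$-modules when, at each step, the objects of finite length are factored out. Geigle \cite{Gei85} found the value $2$ for tame hereditary algebras. If the process stops short then the dimension is said to be undefined, and we write $\KG(A)=\infty$. This happens for wild algebras \cite[Prop.~8.15]{Kra01}, for tubular algebras \cite{Gei86} and for non-domestic string algebras \cite{Schr}.

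Prest conjectured that $\KG(A)$ is defined if and only if $A$ is domestic, and that it is then finite; see \cite[9.1.15]{Pre}. Laking, Prest and Puninski \cite{LPP} completed the case of string algebras, showing that a domestic one has dimension $n+2$, where $n$ is the greatest length of a path in its bridge quiver. There are corresponding results for strongly simply connected algebras \cite{Wen}, cycle-finite algebras \cite{Sko}, standard self-injective algebras of polynomial growth \cite{Pas19}, weighted surface algebras \cite{EJP} and skew-gentle algebras \cite{Sar}. Pastuszak \cite{Pas25} showed that finite dimension implies domestic type for tame algebras with a strongly simply connected Galois covering. All this work depends on the structure of the particular algebras. For an arbitrary algebra, existence of the dimension was known to imply tameness; see \cite{Schl25,Schl26} for recent accounts.

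In this paper we remove all hypotheses on the algebra from this half of the conjecture. We prove (Theorem \ref{main}) that \emph{if $\KG(A)$ is defined then $A$ is domestic and, moreover, all but finitely many Auslander--Reiten components containing a periodic module are homogeneous tubes belonging to its finitely many generic modules}. The dimension is allowed to be any ordinal. We do not prove the converse, which includes the second Brauer--Thrall theorem as the case where there is no generic module. Nor do we prove that the dimension, when defined, is finite.

The proof has two parts. First we show that, when the dimension is defined, every morphism in the infinite radical between periodic modules factors through the Auslander--Reiten orbits of finitely many fixed modules. The model here is a tubular algebra, where a map between two tubular families factors through a family of intermediate slope.

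Then we suppose that infinitely many tubes accumulate, in the Ziegler spectrum, at a generic module $G$ to which they do not belong. Their modules must contain long stretches which resemble $G$; over a string algebra one may think of bands $b^nc$ approaching the band $b$. A functor to Kronecker modules sees such a stretch as a large preprojective, preinjective or regular summand, much as a run $b^n$ in a string may be an image substring, a factor substring or neither. These stretches give morphisms between periodic modules. Most of the work lies in showing that the morphisms avoid the fixed orbits, the reason being that a periodic module with a long stretch is a barrier which an orbit cannot cross.

\vspace{4pt}

The field $k$ is algebraically closed, $A$ is a finite-dimensional $k$-algebra and $\Amod$ is the category of finite-dimensional left modules. We write $D=\Hom_k(-,k)$, $\tau=D\Tr$ and $\rad^\om=\bigcap_n\rad^n$ for the infinite radical of $\Amod$. The notation $\KG(A)<\infty$ means that the dimension is defined. ``Almost all'' means all but finitely many. For Auslander--Reiten theory we refer to \cite{ARS}, and for the Ziegler spectrum to \cite{Pre}.

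Section \ref{secdim} collects the results that we need from the literature, and Section \ref{secper} contains the first part of the proof. Section \ref{sectube} provides what is needed for preprojective and preinjective summands, and Section \ref{secmiss} does the same for regular summands. These are put together in Section \ref{seccount}.

\section{The dimension and the generic modules}\label{secdim}

\subsection{Functors}

Let $\cG$ be the category of $k$-linear functors from $\Amod$ to vector spaces and $\cC$ the abelian subcategory of finitely presented functors. Put $\cC_{<0}=0$, let $\cC_{<\alpha+1}$ consist of the functors which have finite length in $\cC/\cC_{<\alpha}$, and take unions at limit ordinals. For $0\ne F\in\cC$, $\KG(F)$ is the least $\alpha$ with $F\in\cC_{<\alpha+1}$; it depends only on the lattice of finitely presented subfunctors of $F$. We set $\KG(0)=-1$. The dimension $\KG(A)$ is the least $\alpha$ with $\cC_{<\alpha+1}=\cC$, and it equals $\KG(A^{\rm op})$.

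Let $\vec\cC_{<\beta}$ consist of the functors all of whose finitely generated subfunctors are quotients of objects of $\cC_{<\beta}$. This is a localising subcategory of $\cG$. The image of $F\in\cC$ in $\cG/\vec\cC_{<\beta}$ is non-zero if $\KG(F)\ge\beta$ and has finite length if $\KG(F)\le\beta$; see \cite{Her,Kra01}.

The following is known (see \cite[Chpt.~8]{Kra01}), but the proof is short.

\begin{lemma}\label{idem}
If $\KG(A)<\infty$ then the radical of $\Amod$ contains no non-zero idempotent ideal.
\end{lemma}
\begin{proof}
Let $\cI=\cI^2\subseteq\rad$, and write $\cI F$ for the subfunctor of $F$ generated by the images of the $F(u)$, $u\in\cI$. The functors with $\cI F=0$ form a Serre subcategory. Suppose that it contains $\cC_{<\alpha}$, and let $F$ be simple in $\cC/\cC_{<\alpha}$. If some finitely generated $F'\subseteq\cI F$ has $F/F'\in\cC_{<\alpha}$, then $\cI F=F'=\cI F'$, which is zero by Nakayama's lemma. Otherwise every such $F'$ lies in $\cC_{<\alpha}$, and $\cI F=\cI^2F=0$. By induction $\cI$ annihilates every representable functor.
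\end{proof}

\subsection{Generic modules}

A module is {\bf generic} if it is indecomposable, infinite-dimensional and of finite length over its endomorphism ring. An algebra with $\KG(A)<\infty$ is tame \cite[Prop.~8.15]{Kra01}, so the next result applies to it.

\begin{theorem}[{\cite[\S 5]{CB}}]\label{cb}
Let $A$ be tame. There are finitely many generic modules of each endolength, and $A$ is domestic if and only if there are finitely many altogether. For each generic module $G$ there are a ring $R=k[x,g^{-1}]$, with $0\neq g\in k[x]$, and an $A$-$R$-bimodule $M$, free of finite rank over $R$, such that $M\otimes_Rk(x)\cong G$ and $M\otimes_R-$ preserves indecomposability, non-isomorphism and almost split sequences.
\end{theorem}

We fix such a bimodule for each $G$. For a closed point $\lam\in\Spec R$ put $G_\lam[n]=M\otimes_RR/(x-\lam)^n$ and $G_\lam=G_\lam[1]$. For fixed $\lam$ these modules form a component $\cT_\lam$ of the Auslander--Reiten quiver, which is a homogeneous tube. We call these components the {\bf tubes of} $G$. By factoring through almost split maps one sees that a map in $\rad^\om$ starting at $G_\lam[n]$ extends along every inclusion $G_\lam[n]\to G_\lam[n']$. A map to $G_\lam$ which lifts to every $G_\lam[n]$ lies in $\rad^\om$.

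Finitely presented functors are evaluated at arbitrary modules by using a presentation. A point of the Ziegler spectrum is in the closure of a set $\cH$ exactly when it is annihilated by every $F\in\cC$ which vanishes on $\cH$.

\begin{lemma}\label{zg}
Suppose that $\KG(A)<\infty$.

\noindent (1) If $F\in\cC$ and $G$ is generic, then $\dim_{k(x)}F(G)=\dim_kF(G_\lam)$ for almost all $\lam$. Two generic modules with infinitely many tubes in common are isomorphic.

\noindent (2) The closure of an infinite set of finite-dimensional indecomposables contains a generic module.
\end{lemma}
\begin{proof}
(1) The dimension of $F(G)$ is determined by the ranks of finitely many matrices over $R$, and almost all specialisations preserve these ranks. Generic modules with infinitely many common tubes are therefore annihilated by the same functors. They are closed points, so they coincide.

(2) The closure is compact and its finite-dimensional points are open, so the remaining points form a non-empty closed set. A point of maximal Cantor--Bendixson rank in that set has finite endolength \cite[5.3.22]{Pre}; compare \cite[\S 4]{Schl25}.
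\end{proof}

\section{The periodic modules}\label{secper}

An indecomposable $N$ is {\bf stable} if $\tau^jN\ne0$ for all $j\in\mathbb Z$, and {\bf periodic} if $\tau^jN\cong N$ for some $j>0$. A direct sum of periodic indecomposables is also called periodic. Put
\[
Y=A\oplus DA\oplus\rad A\oplus DA/\soc DA,
\]
and let $\cY$ be the union of the $\tau$-orbits of the indecomposable summands of $Y$. Then $\cY$ contains every non-stable indecomposable and every neighbour of one in the Auslander--Reiten quiver: to see the latter, translate the connecting arrow until it meets a projective or an injective. Let $\cN$ be the ideal of maps which factor through $\add\cY$. The stable equivalence $\tau$ induces an autoequivalence of $\Amod/\cN$, which preserves the image of $\rad^\om$.

For periodic $H,H'$, let $\cJ(H,H')$ be spanned by $\cN(H,H')$ and the composites $H\to N\to H'$ in which $N$ is periodic and both maps are in $\rad^\om$. The next result holds for every algebra.

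\begin{prop}\label{factor}
If $H$ and $H'$ are periodic then $\rad^\om(H,H')\subseteq\cJ(H,H')$.
\end{prop}
\begin{proof}
After adding translates we may assume that $\tau H\cong H$ and $\tau H'\cong H'$. Define
\[
F(N)=\Hom(H,N)/\{a: ba\in\cJ(H,H')\mbox{ for all }b:N\to H'\},
\]
and put $f(N)=\dim F(N)$. Then $f$ vanishes on $\cY$. Since the autoequivalence preserves $\cJ/\cN$, we have $f(\tau N)=f(N)$ for stable $N$.

Take a basis $\chi_1,\dots,\chi_r$ of the linear forms on $\Hom(H,H')$ which vanish on $\cJ$. They vanish on maps factoring through injectives so, by the Auslander--Reiten formula $\Ext^1(H',-)\cong D\overline{\Hom}(-,H')$, they define an exact sequence $0\to H\to X\to H'^r\to0$. Its connecting map sends $a:H\to N$ to the forms $b\mapsto\chi_i(ba)$. Hence we have an exact sequence
\[
0\to\Hom(H'^r,-)\to\Hom(X,-)\to\Hom(H,-)\to F\to0.
\]
For indecomposable $N$, let $\delta(N)$ be its multiplicity in $H\oplus H'^r$ minus its multiplicity in $X$. Thus
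\begin{equation}\label{zero}
\sum_N\delta(N)\dim N=0.
\end{equation}
If $0\to\tau N\to E\to N\to0$ is almost split then the resolution of $F$ gives $\delta(N)=f(\tau N)-f(E)+f(N)$. If $N$ is projective it gives $\delta(N)=f(N)-f(\rad N)$. So $\delta$ vanishes on non-stable modules and is $\tau$-invariant on stable ones. Having finite support, it is supported on periodic modules.

Let $\Gamma$ be a component of the stable Auslander--Reiten quiver which contains a periodic module. By \cite{HPR}, all its modules are periodic, and it is either finite or a tube $\mathbb ZA_\infty/\tau^p$. We compute its contribution $\sigma(\Gamma)$ to \eqref{zero}. If $f(N)\neq0$ then all neighbours of $N$ are stable. So, for finite $\Gamma$, collecting the coefficient of each $f(N)$ and using additivity of dimension on the almost split sequence starting at $N$, we get $\sigma(\Gamma)=0$.

Suppose that $\Gamma$ is a tube. Number its $\tau$-orbits from the mouth. Let $f_m$ be the value of $f$ on the $m$-th orbit and $d_m$ the sum of the dimensions of the modules in that orbit, with $f_0=d_0=0$. On this orbit $\delta=2f_m-f_{m-1}-f_{m+1}$. Also $2d_m\ge d_{m-1}+d_{m+1}$, with equality if $f_m\ne0$. Summation by parts gives
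\[
\sigma(\Gamma)=f_nd_{n+1}-f_{n+1}d_n\qquad(n\gg0).
\]
Composites along sectional paths are non-zero, so the $d_m$ are unbounded by the Harada--Sai lemma. Being concave, the sequence $d_m$ is strictly increasing.

The $f_m$, on the other hand, are bounded. Indeed, put $\cI=\rad^\om+\cN$. For $N\in\Gamma$ we have $\cI(N,H')\cI(H,N)\subseteq\cJ(H,H')$, so
\[
f(N)\le\dim\Hom(H,N)/\cI+r\dim\Hom(N,H')/\cI.
\]
Modulo $\cI$, the maps from an indecomposable $Z$ to $N$ are spanned by composites of irreducible maps along paths in $\Gamma$. By the mesh relations we need only the paths which first descend towards the mouth and then ascend. If $Z$ is in the $a$-th orbit there are at most $a$ of these, and if $Z\notin\Gamma$ there are none. The second term is bounded dually.

As $\delta$ has finite support, $f_m$ is eventually linear in $m$, hence eventually a constant $f_\infty$. Thus $\sigma(\Gamma)=f_\infty(d_{n+1}-d_n)\ge0$, and \eqref{zero} forces $f_\infty=0$ for every tube. So the set $\Omega$ of modules $N$ with $f(N)\ne0$, lying in the stable components of the summands of $H$, is finite.

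Choose $n$ so that $\rad^n$ and $\rad^\om$ agree on $\Hom(H,N)$ and on $\Hom(N,H')$ for all $N\in\Omega$. By repeated use of left almost split maps, any element of $\rad^\om(H,H')$ is a sum of composites $ba$, where $a$ is a composite of $n$ irreducible maps from a summand of $H$ to an indecomposable $N$, and $b\in\rad^n(N,H')$. If the path of $a$ meets a non-stable module then $ba\in\cN$. If $f(N)=0$ then $ba\in\cJ$ by the definition of $F$. Otherwise $N\in\Omega$, so $a,b\in\rad^\om$ and again $ba\in\cJ$.
\end{proof}

\begin{theorem}\label{periodic}
Suppose that $\KG(A)<\infty$. Then $\rad^\om(H,H')\subseteq\cN(H,H')$ for all periodic modules $H,H'$.
\end{theorem}
\begin{proof}
Put $\cI_0=\rad$ and $\cI_{\alpha+1}=\cI_\alpha^2$, and take intersections at limit ordinals. This chain reaches an idempotent ideal, which is zero by \ref{idem}. By induction, $\rad^\om(H,H')\subseteq\cI_\alpha(H,H')+\cN(H,H')$ for all periodic $H,H'$. The successor step is \ref{factor}, and the limit step holds because $\Hom(H,H')$ is finite-dimensional.
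\end{proof}

\begin{example}
The orbits of the projectives and injectives alone would not suffice. Over the trivial extension of the Kronecker algebra, which has dimension $2$, let $H$ be a band module. The almost split sequence ending at $H$ is represented by a map from the syzygy of $H$ to $H$. This joins different tubes and does not factor through a projective.
\end{example}

\section{The morphisms to a tube}\label{sectube}

From now on we assume that $\KG(A)<\infty$. Fix a generic module $G$, with $R$ and $M$ as in \ref{cb}, and put $M^*=\Hom_R(M,R)$. To $N\in\Amod$ we attach the finitely generated $R$-modules
\[
L(N)=M^*\otimes_AN,\qquad L'(N)=DN\otimes_AM.
\]
For any $R$-module $U$ we have
\begin{equation}\label{adj}
\begin{aligned}
\Hom_A(N,M\otimes_R U)&=\Hom_R(L(N),U),\\
\Hom_A(M\otimes_R U,N)&=\Hom_R(U,DL'(N)).
\end{aligned}
\end{equation}

\begin{lemma}\label{mult}
The multiplicity of $G_\mu[n]$ as a summand of $N$ equals that of $R/(x-\mu)^n$ as a summand of $L(N)$, and also as a summand of $L'(N)$.
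\end{lemma}
\begin{proof}
By the almost split sequence at $G_\mu[n]$, the first multiplicity is $2h_n-h_{n-1}-h_{n+1}$, where $h_n=\dim\Hom(N,G_\mu[n])$. By \eqref{adj}, $h_n=\dim L(N)/(x-\mu)^nL(N)$, so this expression is also the second multiplicity. For $L'$ use $\Hom(G_\mu[n],N)$.
\end{proof}

\begin{prop}\label{tube}
Let $\lam\in\Spec R$ and let $\cP$ be the set of periodic indecomposables outside $\cT_\lam$. There are maps $y:B\to G_\lam$ and $y':G_\lam\to B'$ in $\rad^\om$ such that, for every $H\in\cP$, every map $H\to G_\lam$ factors through $y$ and every map $G_\lam\to H$ factors through $y'$.
\end{prop}
\begin{proof}
We construct $y$. The same argument for $A^{\rm op}$ and the bimodule $M^*$, which parametrises the dual tubes, gives $y'$.

Suppose first that every map $Y\to G_\lam$ factors through $\add\cP$. Then they all factor through $\add B_0$ for a single $B_0\in\add\cP$, and we may take $\tau B_0\cong B_0$. Suppose that all maps from an indecomposable $Z$ to $G_\lam$ factor through $\add B_0$. Applying $\tau$, all maps $\tau Z\to G_\lam$ do so modulo maps through injectives, and these too factor through $\add B_0$ because $DA$ is a summand of $Y$. The same reasoning applies to $\tau^{-1}Z$. So every map in $\cN$ ending at $G_\lam$ factors through $\add B_0$. By \ref{periodic} this includes every map from $\cP$, and we take for $y$ a right $\add B_0$-approximation.

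Otherwise there is a linear form $\chi\neq0$ on $\Hom(Y,G_\lam)$ which vanishes on the maps factoring through $\add\cP$. Write $\pi_\mu:M\to G_\mu$ for the canonical maps. No summand of $Y$ is in a tube of $G$, so $L(Y)$ is free by \ref{mult} and every map $Y\to G_\lam$ lifts to $M$. Choose $w:Y\to M$ with $\chi(\pi_\lam w)\neq0$.

We regard $L'(G_\lam)$ as a space of linear forms on $\Hom(M,G_\lam)=DL'(G_\lam)$. It is the direct limit of the spaces $D\Hom(M_1,G_\lam)$, where $M_1$ runs over the finite-dimensional submodules of $M$. By \ref{mult} its torsion submodule is one-dimensional. We exhibit two non-zero torsion elements.

The first is $\phi_1:b\mapsto\chi(bw)$. For $\mu\ne\lam$ we have $G_\mu\in\cP$, so $\phi_1$ has zero image in $L'(G_\lam)/(x-\mu)L'(G_\lam)=D\Hom(G_\mu,G_\lam)$. Hence it is torsion, and $\phi_1(\pi_\lam)\neq0$.

For the second, write the Auslander--Reiten pairing of $e\in\Ext^1(G_\lam,N)$ with $b:N\to G_\lam$ as $\langle be\rangle$. Here $\langle-\rangle$ is a linear form on $\Ext^1(G_\lam,G_\lam)$ which is non-zero on the almost split sequence. Let $\xi$ be the extension $0\to M\xrightarrow{x-\lam}M\to G_\lam\to0$. If $M_2\subseteq M$ is finite-dimensional and maps onto $G_\lam$, then $\xi$ is a pushout of
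\[
\xi_1:\ 0\to M_1\to M_2\to G_\lam\to0,\qquad M_1=\{m\in M:(x-\lam)m\in M_2\}.
\]
So $\phi_2:b\mapsto\langle b\xi\rangle$ belongs to $L'(G_\lam)$. It is annihilated by $x-\lam$, and it is non-zero because $\pi_\lam\xi$ is almost split.

Thus, after rescaling $\chi$, we have $\phi_1=\phi_2$. For large enough $M_2$, the module $M_1$ contains $w(Y)$ and
\[
\langle b\xi_1\rangle=\chi(bw)\qquad\mbox{for all }b:M_1\to G_\lam.
\]
Let $H\in\cP$ and $a:M_1\to H$. Then $\langle ba\xi_1\rangle=0$ for all $b:H\to G_\lam$, so $a\xi_1=0$. Therefore $\Ext^1(G_\lam,H)\to\Ext^1(M_2,H)$ is injective. By the Auslander--Reiten formula, every map $H\to G_\lam$ factors, modulo maps through injectives, through the translate $\tau M_2\to\tau G_\lam\cong G_\lam$ of $\pi_\lam|_{M_2}$. Now $\pi_\lam|_{M_2}$ lifts to every $G_\lam[n]$, so it and its translate are in $\rad^\om$. Adding a right $\add DA$-approximation of $G_\lam$ to the translate gives $y$.
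\end{proof}

\section{The missing points}\label{secmiss}

Extend $M$ to a vector bundle $\cM$ on $\mathbb P^1$ with an action of $A$, by taking the $A$-span of any coherent extension inside $M\otimes_R k(x)$. In this section we fix one of the finitely many points of $\mathbb P^1$ outside $\Spec R$, and change the coordinate $x$ so that it is $0$. We temporarily replace $\Spec R$ by an affine neighbourhood of $0$ contained in $\Spec R\cup\{0\}$, and $M$ by the sections of $\cM$ over it. We define $L$ and $L'$ as before. Then \eqref{adj} still holds, as does \ref{mult} for $\mu\ne0$.

Write $\tor U$ for the submodule of elements of $U$ annihilated by a power of $x$, and put
\[
V(N)=\tor L(N),\qquad V'(N)=D\tor L'(N).
\]
These are covariant functors to $k[[x]]$-modules of finite length. The {\bf exponent} of such a module is the least $e$ such that $x^e$ annihilates it.

\subsection{Isogenies}

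A $k[[x]]$-linear natural transformation is an {\bf isogeny} if its kernel and cokernel are annihilated by a single power of $x$. Equivalently, it has a quasi-inverse: a natural transformation in the other direction such that both composites are a power of $x$.

The first lemma is a version, for lattices, of Krause's theorem \cite{Kra97} that $\tau$ fixes the generic modules over a tame algebra.

\begin{lemma}\label{isog}
We have $V'\tau\cong V$, and there is an isogeny $\iota:V'\to V$.
\end{lemma}
\begin{proof}
For a map $\alpha$ between finitely generated free $R$-modules, with transpose $\alpha^{\rm t}$, the torsion submodule of $\coker\alpha^{\rm t}$ is $\Ext^1_R(\coker\alpha,R)$. So there is a natural isomorphism $\tor\coker\alpha^{\rm t}\cong D\tor\coker\alpha$. If $\alpha$ is obtained by applying $M^*\otimes_A-$ to a minimal projective presentation of $N$, then $\coker\alpha=L(N)$ and $\coker\alpha^{\rm t}=\Tr N\otimes_AM=L'(\tau N)$. This proves the first statement.

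Now take a finite free presentation of $M$ over $A\otimes_k R$, and let $M^\sharp$ be the cokernel of its $(A\otimes_kR)$-dual. Applying $DN\otimes_A-$ to the presentation and transposing, we obtain $V'(N)\cong\tor(M^\sharp\otimes_AN)$. The fibre of $M^\sharp$ at $\lam\ne0$ is the sum of $\Tr G_\lam\cong DG_\lam$, which is the fibre of $M^*$, and a projective module $P$.

For almost all $\lam$, the module $M^\sharp$ is free over $R$ near $\lam$, and homomorphisms from $M^\sharp$ to $M^*$ and to $A\otimes_k R$ commute with passage to the fibre. At such a point the isomorphism of fibres lifts to a homomorphism $M^\sharp\to M^*\oplus(P\otimes_kR)$, which is an isomorphism near $\lam$. So there is a homomorphism in the other direction such that both composites are multiplication by a non-zero element of $R$. Apply $\tor(-\otimes_AN)$, which annihilates $P\otimes_kR$.
\end{proof}

For a $k[[x]]$-module $U$ of finite length, the counit and unit of the adjunctions \eqref{adj} induce natural maps
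\[
\eps:V(M\otimes_R U)\to U,\qquad\eta:U\to V'(M\otimes_R U).
\]

\begin{lemma}\label{unit}
The maps $\eps$ and $\eta$ are isogenies of functors of $U$.
\end{lemma}
\begin{proof}
The module $E=M^*\otimes_AM$ is finitely generated over $R\otimes_kR$. Write $s$ and $t$ for the actions of $x$ through $M^*$ and $M$ respectively. Then $L(M\otimes_R U)=E\otimes_RU$, the tensor product being taken using $t$, and $\eps$ is induced by the surjective evaluation map ${\rm ev}:E\to R=(R\otimes_k R)/(s-t)$. Let $E'$ be the kernel of ${\rm ev}$, let $E_0$ be the $(R\otimes_k R)$-torsion submodule of $E$, and put $E_0'=E_0\cap E'$.

The module $E/E_0$ is locally free outside a finite set, and the support of $E_0$ contains only finitely many lines $t=\lam$. So, for almost all $\lam$, $E_0/(t-\lam)E_0$ is the torsion submodule of $E/(t-\lam)E=L(G_\lam)$. By \ref{mult}, away from $s=0$ this torsion submodule is $R/(s-\lam)$. Evaluation is non-zero on it, because the identity of $G_\lam$ does not lift to $G_\lam[2]$. It follows that ${\rm ev}(E_0)\neq0$, and that the support of $E_0'$ meets almost every line $t=\lam$ only where $s=0$. Hence $E'_0$ is annihilated by $s^aq(t)$ for some $a$ and some polynomial $q\ne0$.

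Take $z_0\in E_0$ with ${\rm ev}(z_0)\ne0$ and put $z=s^aq(t)z_0$. Then $(s-t)z=0$. So $u\mapsto z\otimes u$ maps $U$ into $V(M\otimes_R U)$, and its composite with $\eps$ is multiplication by ${\rm ev}(z)\neq0$. This bounds the cokernel of $\eps$.

Evaluation splits over the second factor $R$, so the kernel of $\eps$ is the $s$-power torsion of $E'\otimes_RU$. We must therefore bound the exponent of the $s$-power torsion of $E'/t^nE'$ independently of $n$. Localise at $s=t=0$ and consider $E_1\subseteq E_0'\subseteq E'$, where $E_1$ is the $t$-power torsion of $E'$. The upper two factors have no $t$-torsion, so the filtration remains exact modulo $t^n$, and we can treat the factors separately. The module $E_1/t^nE_1$ is finitely generated and is independent of $n$ for large $n$. The factor $E_0'/E_1$ is annihilated by $s^a$. Finally, $E'/E_0'$ is torsion-free over a regular local ring of dimension two, so it embeds in its free double dual with a cokernel $C$ of finite length. The $s$-power torsion of its reduction modulo $t^n$ is isomorphic to a submodule of $C$. This gives the bound.

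We have $L'(M\otimes_R U)=DU\otimes_RE$, now using $s$, and $D\eta$ is induced by ${\rm ev}$. So the same proof, with $s$ and $t$ interchanged, applies to $\eta$.
\end{proof}

\begin{prop}\label{W}
For each sufficiently large $l$ there is $c$ such that $W=x^lV$ has the following properties.

\noindent (1) $W(Y)=0$.

\noindent (2) There are isogenies $W\tau\to W$ and $W\tau^{-1}\to W$ whose kernels and cokernels are annihilated by $x^c$.

\noindent (3) For all $N,N'\in\Amod$ and every $k[[x]]$-linear map $g:W(N)\to W(N')$, there is $u:N\to N'$ with $W(u)=x^cg$.
\end{prop}
\begin{proof}
Part (1) is clear, and it shows that $W\tau$ and $W\tau^{-1}$ are well-defined functors. By \ref{isog} there is an isogeny $W\to x^lV'$, and hence an isogeny $W\tau\to x^lV'\tau\cong W$. Composing a quasi-inverse of this with $\tau^{-1}$ gives the other isogeny in (2).

For (3), choose quasi-inverses $\iota'$ and $\eps'$ with $\iota\iota'=x^d$ and $\eps'\eps=x^d$. The composite $\eps\iota\eta$ is a natural endomorphism of the identity functor on $k[[x]]$-modules of finite length, and it is an isogeny. So it is multiplication by $x^aw$ for some $a$ and some unit $w$. Consequently $x^d\iota\eta=x^aw\eps'$.

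Let $g:V(N)\to V(N')$ be $k[[x]]$-linear and put $U=V(N')$. Since $V(N)$ is a summand of $L(N)$, \eqref{adj} gives $u_1:N\to M\otimes_R U$ with $\eps V(u_1)=x^awg$. Since $V'(N')$ is a summand of $DL'(N')$, it also gives $u_2:M\otimes_R U\to N'$ with $V'(u_2)\eta=\iota'$. Then
\[
x^dV(u_2u_1)=V(u_2)\eps'x^awg=x^dV(u_2)\iota\eta g=x^d\iota V'(u_2)\eta g=x^{2d}g.
\]
So, if $l\ge d$, the map $V(u_2u_1)$ agrees with $x^dg$ on $W(N)$. By decomposing into cyclic modules we see that every map $W(N)\to W(N')$ is the restriction of such a $g$. Thus (3) holds for any $c\ge d$.
\end{proof}

\subsection{Small functors}

Write $W[x^j]$ for the kernel of $x^j$ on $W$. For $n\ge1$ let
\[
W_n=\ker\bigl(x:x^{n-1}W/x^nW\to x^nW/x^{n+1}W\bigr).
\]
The dimension of $W_n(N)$ is the number of cyclic summands of length $n$ in $W(N)$. The same formula with $x^lL$ in place of $W$ gives an isomorphic functor, and the functors $L/x^iL=(M^*/x^iM^*)\otimes_A-$ are finitely presented. So $W_n\in\cC$. For $i\ge0$ and $j\ge1$, multiplication by $x^{j-1}$ induces an isomorphism
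\begin{equation}\label{cell}
\frac{x^iW\cap W[x^j]}{(x^{i+1}W\cap W[x^j])+(x^iW\cap W[x^{j-1}])}\cong W_{i+j},
\end{equation}
as one checks on cyclic modules.

For the rest of the section assume that the exponents of the modules $V(N)$ are unbounded; otherwise \ref{missing} below is immediate. Let $\alpha$ be the least ordinal such that $\KG(W_n)<\alpha$ for almost all $n$. Increasing $l$ only shifts the index $n$, so we may arrange that $\KG(W_n)<\alpha$ for all $n$. We fix such an $l$, and then $c$ as in \ref{W}.

Call $\Phi\in\cG$ {\bf small} if it has finite length in $\cG/\vec\cC_{<\beta}$ for some $\beta<\alpha$. The small functors form a Serre subcategory of $\cG$.

\begin{lemma}\label{small}
(1) For all $i,j$ the functor $W[x^j]/(x^iW\cap W[x^j])$ is small.

\noindent (2) For all $b,j$, neither $W/(xW+W[x^b])$ nor $\bigl((x^bW\cap W[x^{j+1}])+W[x^j]\bigr)/W[x^j]$ is small.

\noindent (3) If $\Phi(Y)=0$, then $\Phi$ is small if and only if $\Phi\tau$ is small, and similarly for $\tau^{-1}$.
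\end{lemma}
\begin{proof}
By \eqref{cell}, the functor in (1) has a finite filtration with factors of the form $W_n$. Each functor in (2) has an infinite chain of subfunctors whose successive factors include almost all the $W_n$. For any $\beta<\alpha$, infinitely many of these have $\KG(W_n)\geq\beta$, so are non-zero in $\cG/\vec\cC_{<\beta}$.

For (3), composition with $\tau$ is an equivalence from the functors vanishing on injectives to those vanishing on projectives. It preserves finite generation, finite presentation and lattices of subfunctors, hence also $\KG$. If a functor vanishing on injectives is a quotient of $F\in\cC_{<\beta}$, we may replace $F$ by its quotient by the finitely generated subfunctor generated by $F(DA)$; similarly for projectives. So the equivalence respects membership of $\vec\cC_{<\beta}$, and therefore length modulo this subcategory.
\end{proof}

In the rest of this section, subfunctors are understood to be $k[[x]]$-linear.

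\begin{lemma}\label{sub}
Let $\Psi$ be a subfunctor of $W$ and let $p,q\ge0$.

\noindent (1) If there is no $b$ with $\Psi\subseteq x^{q+1}W+W[x^b]$, then $x^{q+c}W\subseteq\Psi$.

\noindent (2) If there is no $b$ with $x^bW\cap W[x^{p+1}]\subseteq\Psi$, then $\Psi\subseteq W[x^{p+c}]$.
\end{lemma}
\begin{proof}
(1) Let $w\in W(N')$, say $x^bw=0$. Choose $v\in\Psi(N)$ outside $x^{q+1}W+W[x^b]$, and decompose $W(N)$ into cyclic modules. Some component of $v$ is $x^h$ times a generator of a summand of length greater than $b$, with $h\le q$. Send that generator to $x^{q-h}w$ and the other summands to $0$. The resulting map $g$ has $g(v)=x^qw$, so $x^{q+c}w\in\Psi(N')$ by \ref{W}(3).

(2) Suppose that $v\in\Psi(N)$ and $x^{p+c}v\ne0$, and let $b$ be the exponent of $W(N)$. Some component of $v$ is $x^h$ times a generator of a cyclic summand of length $n>h+p+c$. Any $w\in x^bW(N')$ with $x^{p+1}w=0$ can be written as $x^{h+c}w'$, and then $x^nw'=0$. Sending the generator to $w'$ and the other summands to $0$, we get $g$ with $x^cg(v)=w$. So $w\in\Psi(N')$, contrary to the hypothesis.
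\end{proof}

\subsection{The barrier}

An isogeny allows exponents to change by a bounded amount at each application of $\tau$. We now show that, in the presence of a suitable periodic module, these changes cannot accumulate along an orbit.

\begin{prop}\label{barrier}
Suppose that $\tau H\cong H$ and that $W(H)$ has exponent $e\ge3c$. Then $x^{e+2c}W(Z)=0$ for every $Z\in\cY$.
\end{prop}
\begin{proof}
Call a functor $\Phi$ {\bf admissible} if $\Phi(H)=0$ and $\Phi\cong\Psi/\Psi'$, where $\Psi'\subseteq\Psi\subseteq W$ and, for some $a$, $x^aW\subseteq\Psi$ and $\Psi'\subseteq W[x^a]$. We claim that an admissible $\Phi$ has subfunctors $\Phi''\subseteq\Phi'$ such that $\Phi''$ and $\Phi/\Phi'$ are small, while $(\Phi'/\Phi'')\tau$ and $(\Phi'/\Phi'')\tau^{-1}$ are admissible.

Let $q$ and $p$ be the greatest integers such that, for large $b$,
\[
\Psi\subseteq x^qW+W[x^b]\qquad\mbox{and}\qquad x^bW\cap W[x^p]\subseteq\Psi'.
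\]
They exist, and are at most $a$, because exponents are unbounded. By \ref{sub}, $x^{q+c}W\subseteq\Psi$ and $\Psi'\subseteq W[x^{p+c}]$. Since $\Psi(H)=\Psi'(H)$, it follows that $e\le p+q+2c$, so $p+q\ge c$. Put
\[
\Psi_1=\Psi\cap x^qW,\qquad\Psi_2=(\Psi'+W[x^p])\cap x^qW,
\]
and let $\Phi'$ and $\Phi''$ be the images in $\Phi$ of $\Psi_1$ and $\Psi_1\cap\Psi_2$. Then $\Phi/\Phi'$ is a subquotient of $W[x^b]/(x^qW\cap W[x^b])$, and $\Phi''$ is a subquotient of $W[x^p]/(x^bW\cap W[x^p])$. Both are small by \ref{small}(1).

We have $\Phi'/\Phi''\cong(\Psi_1+\Psi_2)/\Psi_2$. Taking inverse images under the epimorphism $x^q:W\to x^qW$, we can write this as $\widetilde\Psi/\widetilde\Psi'$ with
\[
x^cW\subseteq\widetilde\Psi,\qquad W[x^{p+q}]\subseteq\widetilde\Psi'\subseteq W[x^{p+q+c}].
\]
Let $\theta:W\tau\to W$ be the isogeny of \ref{W}(2). Because $p+q\ge c$, its kernel is contained in $\widetilde\Psi'\tau$. Hence
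\[
(\Phi'/\Phi'')\tau\cong\theta(\widetilde\Psi\tau)/\theta(\widetilde\Psi'\tau).
\]
The numerator contains $x^{2c}W$ and the denominator is contained in $W[x^{p+q+c}]$. The functor vanishes on $H$ because $\tau H\cong H$, so it is admissible. The argument for $\tau^{-1}$ is the same, and the claim is proved.

Now let $Z=\tau^jZ_0$, with $Z_0$ a summand of $Y$. Start with the admissible functor $W/W[x^e]$ and apply the claim $|j|$ times, using $\tau$ throughout if $j\ge0$ and $\tau^{-1}$ otherwise. Transport the subfunctors obtained at each stage back to $W/W[x^e]$; by \ref{small}(3) this preserves smallness. We obtain
\[
W[x^e]\subseteq\Theta''\subseteq\Theta'\subseteq W,
\]
where $\Theta''/W[x^e]$ and $W/\Theta'$ are small, and $(\Theta'/\Theta'')(Z)$ is the value of an admissible functor at $Z_0$. That value is zero since $W(Y)=0$. By \ref{small}(2), we may apply \ref{sub}(1) to $\Theta'$ with $q=0$, and \ref{sub}(2) to $\Theta''$ with $p=e$. Therefore
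\[
x^cW(Z)\subseteq\Theta'(Z)=\Theta''(Z)\subseteq W[x^{e+c}](Z),
\]
as required.
\end{proof}

\begin{cor}\label{missing}
Let $\cH$ be a set of periodic indecomposables lying in pairwise different Auslander--Reiten components. Then the exponents of the modules $\tor L'(H)$, $H\in\cH$, are bounded.
\end{cor}
\begin{proof}
If not then, by \ref{isog}, the exponents of the $W(H)$ are unbounded. Apply \ref{barrier} to the sum of the $\tau$-orbit of a suitable member of $\cH$. We obtain $e$ such that $x^{e+2c}W(u)=0$ for all $u\in\cN$. Choose distinct $H,H'\in\cH$ for which $W(H)$ and $W(H')$ have exponent greater than $e+3c$. There is $g:W(H)\to W(H')$ with $x^{e+3c}g\neq0$, and by \ref{W}(3) there is $u:H\to H'$ with $W(u)=x^cg$. Then $u\notin\cN$. But $u$ joins different components, so $u\in\rad^\om$, contradicting \ref{periodic}.
\end{proof}

\section{Counting the generic modules}\label{seccount}

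We return to the original $R$ and $M$, and keep the bundle $\cM$ and the assumption that $\KG(A)<\infty$.

\begin{prop}\label{nolimit}
Let $\cH$ be a set of periodic indecomposables lying in pairwise different Auslander--Reiten components, none of which is a tube of $G$. Then $G$ is not in the closure of $\cH$.
\end{prop}
\begin{proof}
Twist $\cM$ so that $H^1(\cM)=0$; this does not change the isomorphism types of its restrictions to affine open sets. For a coherent sheaf $\cF$ on $\mathbb P^1$ which is torsion or is $\cO(m)$ with $m\ge0$, put $T\cF=H^0(\cM\otimes\cF)$, and let $[\cF]$ be the Kronecker module $H^0(\cF(-1))\rightrightarrows H^0(\cF)$. This gives all the regular and all the indecomposable preprojective Kronecker modules. For $N\in\Amod$ define the Kronecker module
\[
QN=\bigl(\Hom_A(T\cO(1),N)\rightrightarrows\Hom_A(T\cO,N)\bigr).
\]
The standard projective resolution of $[\cF]$ corresponds to an exact sequence $0\to\cO^a\to\cO^b\oplus\cO(1)^d\to\cF\to0$. This remains exact under $T$, since $H^1(\cM)=0$. Hence, naturally,
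\[
\Hom_A(T\cF,N)=\Hom([\cF],QN).
\]
Write $S_\nu[n]$ for the indecomposable torsion sheaf of length $n$ at $\nu\in\mathbb P^1$, and $S_\nu=S_\nu[1]$. Thus $TS_\lam[n]=G_\lam[n]$ for $\lam\in\Spec R$. We show that, up to isomorphism, only finitely many indecomposables occur as summands of the $QH$, $H\in\cH$.

First consider regular summands. As in \ref{mult}, the multiplicity of $[S_\nu[n]]$ in $QN$ is the number of cyclic summands of length $n$ at $\nu$ in $L'(N)$, where $L'$ is formed over an affine neighbourhood of $\nu$. So for $N=H\in\cH$ there are no such summands if $\nu\in\Spec R$, by \ref{mult}. At each of the finitely many other points, $n$ is bounded by \ref{missing}.

Now fix $\lam\in\Spec R$ and take $y,y'$ as in \ref{tube}. If $I$ is an indecomposable preinjective summand of $QH$, there is a non-zero map $[S_\lam]\to I$. By \ref{tube} it factors through the map $[S_\lam]\to QB'$ corresponding to $y'$. Since $y'\in\rad^\om$, the latter extends to every $[S_\lam[n]]$, so its image lies in the preinjective part of $QB'$. Hence that part has a non-zero map to $I$, which bounds the dimension of $I$.

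Finally let $[\cO(m)]$ be a summand of $QH$, and let $a:T\cO(m)\to H$ correspond to its inclusion. Consider the exact sequence
\[
\zeta:\ 0\to T\cO(m)\to T\cO(m+1)\to G_\lam\to0.
\]
A split monomorphism from $[\cO(m)]$ cannot extend to $[\cO(m+1)]$, so $a\zeta\ne0$. By the Auslander--Reiten formula there is $b:H\to G_\lam$ with $ba\zeta\neq0$, and by \ref{tube} we can write $b=yb'$.

Suppose that $[\cO(m)]$ is larger than every indecomposable preprojective summand of $QB$. The components of the map $[\cO(m)]\to QB$ corresponding to $b'a$ are then zero on the preprojective summands. On the preinjective summands, and on the regular summands at points other than $\lam$, they extend to $[\cO(m+1)]$, because $\Ext^1([S_\lam],-)$ vanishes there. Each remaining component contributes to $ba$ a composite
\[
T\cO(m)\to G_\lam[n]\to B\xrightarrow{y}G_\lam,
\]
whose first map comes from a map of sheaves $\cO(m)\to S_\lam[n]$. The map $G_\lam[n]\to G_\lam$ is in $\rad^\om$, so extends to $G_\lam[n+1]$, and the composite $\cO(m)\to S_\lam[n]\to S_\lam[n+1]$ extends to $\cO(m+1)$. Thus $ba$ extends to $T\cO(m+1)$, contradicting $ba\zeta\ne0$. So $m$ is bounded.

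The finitely many summands of the $QH$ form a closed subset of the Ziegler spectrum of the Kronecker algebra. So there is a finitely presented functor $F_0$ which vanishes on them but not on the generic Kronecker module. By \ref{zg}(1), $F_0([S_\lam])\ne0$ for almost all $\lam$. The functor $F=F_0Q$ is finitely presented and vanishes on $\cH$. For $\lam\in\Spec R$ the module $[S_\lam]$ is a summand of $QG_\lam$, by the computation of regular summands above. Hence $F(G_\lam)\ne0$ for almost all $\lam$, and $F(G)\ne0$ by \ref{zg}(1).
\end{proof}

We can now prove the implication in Prest's conjecture that was stated in the introduction.

\begin{theorem}\label{main}
Let $A$ be a finite-dimensional algebra over an algebraically closed field, and suppose that its Krull--Gabriel dimension is defined. Then $A$ has only finitely many generic modules, so is domestic. Furthermore, all but finitely many of the Auslander--Reiten components of $A$ which contain a periodic module are tubes of these generic modules.
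\end{theorem}
\begin{proof}
By \ref{cb} we can list the generic modules in a finite or infinite sequence $G^1,G^2,\dots$. Suppose that, for every $n$, there are infinitely many components which contain a periodic module and are not tubes of any $G^i$ with $i\le n$. Choose periodic indecomposables $H_1,H_2,\dots$ in pairwise different components, such that $H_n$ is in no tube of any $G^i$ with $i\le n$. By \ref{zg}(2), some $G^m$ is in the closure of $\{H_n:n\geq1\}$. Finite-dimensional points are closed, so $G^m$ is in the closure of $\{H_n:n\ge m\}$. This contradicts \ref{nolimit}.

So, for some $n$, almost all components containing a periodic module are tubes of the $G^i$ with $i\le n$. Any generic module then has infinitely many tubes in common with one of these, and is isomorphic to it by \ref{zg}(1).
\end{proof}

The Krull--Gabriel dimension is undefined exactly when the lattice of pp formulas contains a densely ordered chain. Over a countable ring this implies that the Ziegler spectrum has continuum many points; see \cite{Zie} and \cite[\S 7.2]{Pre}. So we have the following.

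\begin{cor}
If $A$ is not domestic then its lattice of pp formulas contains a densely ordered chain. If, in addition, $k$ is countable, then $A$ has $2^{\aleph_0}$ indecomposable pure-injective modules.
\end{cor}

Prest's conjecture now holds in full for any class of algebras whose domestic members are known to have finite dimension. For instance, Pastuszak \cite[Thm.~8.1]{Pas19} showed that a representation-infinite domestic standard self-injective algebra has dimension $2$. We can therefore drop the assumption of polynomial growth from his result.

\begin{cor}
A standard self-injective algebra has Krull--Gabriel dimension $0$ if it is representation-finite, $2$ if it is representation-infinite and domestic, and $\infty$ otherwise.
\end{cor}

\end{document}
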